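\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Triple lines in the complex plane]
{On Triple Lines in the Complex Plane\\ --- cubic curves and the Sylvester--Gallai problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

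\begin{abstract}
Elekes and Szab\'o conjectured that a large set of $n$ points in the real plane with $cn^2$ triple lines has ten points on a cubic. We prove a strong form of this conjecture in the \emph{complex} plane. If the number of points on a line is bounded, then all but $\eps n^2$ of the collinear triples lie on boundedly many irreducible cubics. It follows that such a set has $o(n^2)$ four-point lines and at least $(1-o(1))n$ ordinary lines. In particular, complex Sylvester--Gallai configurations whose lines have bounded size are themselves of bounded size, and only finitely many Steiner triple systems can be realised in the complex plane.
\end{abstract}

\maketitle

\section{Introduction}

A line is a \emph{triple line} of a finite planar set if it contains at least three of its points, and an \emph{ordinary line} if it contains exactly two. The Orchard Problem asks for sets with many three-point lines, and the Sylvester--Gallai problem for sets with few ordinary lines. For large real sets both were settled in \cite{GT}.

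\begin{thm}[Green--Tao]
If $n$ is large, then $n$ non-collinear points of $\BR^2$ determine at least $n/2$ ordinary lines, and at most $\lfloor n(n-3)/6\rfloor+1$ lines with exactly three points.
\end{thm}

The proof starts from Euler's formula. It describes only sets that are very close to optimal, and it does not apply in the complex plane, where the first assertion is false. Here are three sets with a quadratic number of triple lines.

\begin{ex}\label{ex:group}
A subgroup of order $n$ of a smooth cubic has $n^2/6+O(n)$ triple lines and $n-O(1)$ ordinary lines.
\end{ex}

\begin{ex}\label{ex:fermat}
The \emph{Fermat configuration} consists of the $3m$ points $(0:1:-\zeta)$, $(-\zeta:0:1)$, $(1:-\zeta:0)$ with $\zeta^m=1$. It lies on three lines, and for $m\ge3$ it has no ordinary line.
\end{ex}

\begin{ex}\label{ex:lattice}
The lattice $\{1,\dots,m\}^2$ has $n=m^2$ points, and no cubic contains more than $3\sqrt n$ of them.
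\end{ex}

The last two examples contain long lines. We shall show that, in the absence of long lines, cubics account for almost all collinear triples of any complex point set.

\section{Problems and results}

\subsection*{A conjecture}

\begin{conj}[Elekes--Szab\'o \cite{ES}]\label{conj}
If $n>n_0(c)$ points of $\BR^2$ determine $cn^2$ triple lines, then ten of them lie on a cubic.
\end{conj}

Elekes and Szab\'o also proposed two stronger statements. The first is that arbitrarily large subsets, themselves with quadratically many triple lines, lie on a cubic. The second is that an irreducible cubic contains a positive proportion of the points if no four are collinear. They proved that an irreducible curve of bounded degree carrying such a set is a cubic, and they raised the complex case. Raz, Sharir and de Zeeuw \cite{RSZ} extended the result on curves to $\BC^2$. Solymosi \cite{So} treated three mutually avoiding real sets. For further background see \cite{dZ,Sa}.

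A non-collinear set with no ordinary line is a \emph{Sylvester--Gallai configuration}. Over $\BC$ these are planar \cite{Ke} and satisfy Hirzebruch's inequality \cite{Hi}. The known ones are those of Example~\ref{ex:fermat} and two sporadic sets, due to Klein and Wiman; see \cite{HH}. It is open whether there are others, even when every line has exactly three points. Small cases of this question on Steiner triple systems are excluded in \cite{Li,KST}.

\subsection*{Results}

\begin{defn}
A \emph{$k$-grid} consists of distinct points $a_i,b_j$ ($0\le i,j<k$) and $c_m$ ($0\le m\le 2k-2$) such that the triples $a_i,b_j,c_{i+j}$ are collinear and lie on $k^2$ distinct lines.
\end{defn}

\begin{thm}\label{thm:main}
For every $c>0$ and $k$ there are $c^*>0$ and $n_0$ with the following property. If a set $\CH\subset\BP^2(\BC)$ of $n>n_0$ points has $cn^2$ triple lines, then either
\begin{enumerate}[(i)]
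\item $\CH$ contains a $k$-grid lying on a reducible cubic; or
\item an irreducible cubic contains at least $c^*n$ points of $\CH$, and these determine at least $c^*n^2$ triple lines.
\end{enumerate}
\end{thm}

In case (i) at least $k/3$ points are collinear. Indeed, each of the $k^2$ triples has a point on a line component, and each point is in at most $k$ of the triples. Thus Conjecture~\ref{conj} and both stronger statements hold over $\BC$, and in particular over $\BR$.

\begin{thm}\label{thm:cover}
Let $\CH\subset\BP^2(\BC)$ have $n>n_0(\ell,\eps)$ points, at most $\ell$ on a line. Then all but $\eps n^2$ of its collinear triples lie on one of $O_{\ell,\eps}(1)$ irreducible cubics. Consequently, for fixed $\ell$, only $o(n^2)$ lines contain four or more points of $\CH$.
\end{thm}

The last assertion answers the four-in-a-line problem of Erd\H{o}s (see \cite{ES}), even for complex points.

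\begin{thm}[Complex Sylvester--Gallai theorem]\label{thm:SG}
For fixed $\ell$, any $n$ points of $\BP^2(\BC)$ with at most $\ell$ on a line determine at least $(1-o(1))n$ ordinary lines.
\end{thm}

This is asymptotically sharp by Example~\ref{ex:group}, and the bound on collinear points cannot be omitted by Example~\ref{ex:fermat}. It shows that a Sylvester--Gallai configuration with at most $\ell$ points on a line has $O_\ell(1)$ points. Dually, there is an absolute bound on the size of a complex line arrangement having only triple points. Counting pairs also gives the complex orchard bound $n(n-3)/6+o(n)$ for the three-point lines of a set as in Theorem~\ref{thm:SG}. Our constants are not effective.

\subsection*{The structure of the paper}

Section~\ref{sec:groups} shows that a group structure on the triples forces a cubic. Section~\ref{sec:val} treats configurations which degenerate at a valuation. Section~\ref{sec:local} studies the neighbourhood of a typical triple line and shows that, in a counterexample, it has no such degeneration. Section~\ref{sec:heights} derives a contradiction from this with the product formula. Section~\ref{sec:lines} deduces the three theorems.

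Several ideas are borrowed. Propagating a cubic along a grid is done in \cite{ES,GT}. Small dense subconfigurations are used in \cite{So}, and nearly parallel families of complex lines in \cite{To}. Studying all solutions of the linear relations given by the triples comes from \cite{BDWY}. The auxiliary determinant is in the manner of Bombieri and Pila \cite{BP}. Working with all places of a field at once also has precedents in recent work on distance problems.

\section{Collinearity and groups}\label{sec:groups}

\subsection*{Systems and families}

A \emph{system} is a finite set $T\subset A\times B\times C$ of triples, any two of which share at most one vertex. The \emph{parts} $A,B,C$ are disjoint, unused vertices are discarded, and $n$ denotes the number of vertices. A \emph{model} is an injective map of the vertices to a projective space, over a field of characteristic $0$, which takes the triples to collinear triples on distinct lines.

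Fix $k\ge10$. Every system below comes with an \emph{original} planar model in which no $k$-grid made of its triples lies on a reducible cubic. Subsystems inherit this model. We shall use many other models, but cubics always refer to the original one.

A \emph{family} is a sequence of systems with $n\to\infty$ and $|T|\gg n^2$. We pass freely to \emph{subfamilies}, that is, to subsequences and to subsystems with $\gg n^2$ triples. A family is \emph{cubic} if, along a subsequence, an irreducible cubic contains $\gg n^2$ of its triples. A class of systems is \emph{cubic} if all families in it are. For a cubic class the conclusion is automatically uniform: for every $c>0$ there is a $\beta>0$ such that every large member with $cn^2$ triples has $\beta n^2$ triples on an irreducible cubic.

\begin{thm}\label{thm:families}
Every family is cubic.
\end{thm}

If each part is divided into classes, a \emph{fibre} is the set of triples belonging to three given classes.

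\begin{lem}\label{lem:glue}
A family is cubic in each of the following cases.
\begin{enumerate}[(i)]
\item To each of $\gg n^2$ triples we can assign an irreducible cubic containing it, so that only $O(1)$ cubics are assigned at any vertex of $A\cup B$.
\item There are $\gg n^2$ triples in fibres which belong to a fixed cubic class and have $\gg w^2$ triples. Here $w$ is the total size of the three classes of the fibre, and $w\to\infty$ uniformly.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose $\Gamma$ is assigned to $t_\Gamma$ triples, at $n_\Gamma$ vertices of $A\cup B$. Then $t_\Gamma\le n_\Gamma^2$ and $\sum n_\Gamma\ll n$. So $n^2\ll\sum t_\Gamma\ll n\max t_\Gamma^{1/2}$.

(ii) Each such fibre has $\gg w^2$ triples on an irreducible cubic, which therefore contains $\gg w$ vertices of each of the three classes. Two such cubics share at most nine points, so each class receives $O(1)$ cubics. Apply (i).
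\end{proof}

\subsection*{Grids and labellings}

\begin{lem}\label{lem:grid}
In a $(k+2)$-grid indexed by $-1\le i,j\le k$, the $k$-grid given by $0\le i,j<k$ lies on a cubic.
\end{lem}

\begin{proof}
For $0\le i,j<k$ and $m=i+j$, call the nine points $a_{i'},b_{j'},c_{m'}$ with $|i'-i|,|j'-j|,|m'-m|\le1$ the \emph{hexagon} $(i,j)$. They are the intersections of the grid lines $(i+1,j-1)$, $(i,j+1)$, $(i-1,j)$ with the grid lines $(i-1,j+1)$, $(i+1,j)$, $(i,j-1)$. By Chasles' theorem, a cubic through eight of them contains the ninth.

The indices form a triangular lattice, with steps $(1,0)$, $(0,1)$, $(1,-1)$. Two adjacent hexagons have eleven points in all. A cubic through eight points of the first and one further point of the second contains all eleven. A hexagon forming a triangle with two others has only one point outside their union. So the cubic extends to every hexagon.
\end{proof}

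A \emph{labelling} maps the vertices to an Abelian group whose finite subgroups are cyclic, so that the labels of each triple have sum $0$. Its level sets divide each part into classes.

\begin{lem}\label{lem:label}
\begin{enumerate}[(i)]
\item A family with a labelling that is injective on each part is cubic.
\item A family is cubic if $\gg n^2$ of its triples lie in fibres of a labelling which belong to a fixed cubic class.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Identify vertices with their labels. By the Balog--Szemer\'edi--Gowers theorem and the Green--Ruzsa form of Freiman's theorem (see \cite{TV}), we may pass to a subfamily in which $A$ and $B$ lie in translates of one proper coset progression of bounded rank and size $O(n)$. Its subgroup is cyclic, so we may treat it as a box.

The multidimensional Szemer\'edi theorem \cite{FK}, with the usual averaging over subgrids, gives $\gg n^3$ choices of $(a,b,e)$ such that $(a+ie,b+je)$ belongs to a triple for all $-1\le i,j\le k$. Only $O(1)$ elements have order at most $2k+3$. Fix an $e$ of larger order that works for $\gg n^2$ pairs $(a,b)$. By Lemma~\ref{lem:grid}, each pair gives a $k$-grid on a cubic, and this cubic is irreducible. It is determined by the ten vertices $a,\dots,a+9e$, and also by $b,\dots,b+9e$. Apply Lemma~\ref{lem:glue}(i).

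(ii) Call a fibre on the classes $A',B',C'$ \emph{thin} if it has fewer than $\eta(|A'||B'|+|B'||C'|+|C'||A'|)$ triples. Two classes determine the fibre, so thin fibres hold at most $\eta n^2$ triples. Discard them. Every other fibre has $\gg w^2$ triples, where $w=|A'|+|B'|+|C'|$. If $\gg n^2$ triples lie in fibres with bounded $w$, keep a random vertex of each class and apply (i). Otherwise apply Lemma~\ref{lem:glue}(ii).
\end{proof}

\section{Collinearity and valuations}\label{sec:val}

In a planar model, choose coordinates so that $(0:0:1)$ is not on the line of any triple. Write a vertex as $v=(1:x_v:y_v)$, or as $(0:1:y_v)$ with $x_v=\infty$. We call $x$ a \emph{projection}; it is injective on each triple. We identify the triple lying on the line $y=u+sx$ with the point $p=(u,s)$ of the dual plane. The triples through $v$ then lie on the line $f_v=0$, where
\[
f_v(u,s)=u+sx_v-y_v .
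\]
Valuations are written multiplicatively and may have any rank. A bar denotes reduction.

\subsection*{Separating the parts}

\begin{lem}\label{lem:sep}
Let $x$ be a projection of a family over a valued field, or over $\BC$. Some subfamily has a labelling such that on each fibre, after a M\"obius transformation, the three values of $x$ on any triple have chordal distances $\gg1$. For a valuation this means that $\bar x$ is injective on each triple, and in addition:
\begin{enumerate}[(a)]
\item if all values of $|x|$ on $A\cup B$ are smaller than all those on $C$, then $\bar x$ is constant on $C$ in each fibre;
\item if all values of $|x|$ on $B$ are smaller than all those on $A$, and $x=\infty$ on $C$, then $\bar x$ is constant on $B$ and on $C$ in each fibre.
\end{enumerate}
\end{lem}

\begin{proof}
We argue over $\BC$, with a small constant $\delta$. For a valuation, read $\asymp$ as equality and $O(\delta)$ as ``smaller than $1$'', and take labels in the value group.

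We may assume that $|x_a-x_b|$ is the least of the three distances in every triple. Order the triples through each $a$ by this distance, and match each triple of the farther half with each $B$-vertex $b'$ of the nearer half. By averaging, one vertex $b'$ satisfies $|x_a-x_{b'}|\le|x_a-x_b|$ for $\gg n^2$ triples. Translate $x_{b'}$ to $0$. Interchanging $A$ and $B$ if necessary, we have on a subfamily
\[
|x_b|\le|x_a|\asymp|x_a-x_b| .
\]
It now suffices to find a labelling for which $|x_a|$ is constant, up to a bounded factor, on each fibre. Dividing $x$ by one such $x_a$ then gives all the assertions.

Suppose $|x_b|\asymp|x_a|$ on a subfamily. Use the integer parts of $\log|x_a|$ and $-\log|x_b|$ as labels, and fix their bounded sum by passing to a further subfamily. The case $|x_c|\asymp|x_a|$ is the same. We are left with the case that $|x_b/x_a|$ and $|x_a/x_c|$ are $O(\delta)$ on every triple.

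Normalise $f_c$ as $u/x_c+s-\mathrm{const}$. For a fixed $a$, use the coordinates $(u,x_as)$. The line of $a$ has direction $(1,-1)$. For the triples through $a$, the functions $f_b$ and $x_af_c$ have linear parts $(1,O(\delta))$ and $(O(\delta),1)$.

Take three triples $p,p',p''$ through $a$, of which $p',p''$ are the closest pair. Both are then at distance $\asymp\rho$ from $p$, for some $\rho>0$. Let $z$ be the crossing of the $B$-line $b'$ of $p'$ with the $C$-line $c''$ of $p''$. Up to $O(\delta)\rho$, it has the first coordinate of $p'$ and the second coordinate of $p''$. Hence the vertices $a,b,c$ of $p$ satisfy
\[
|f_b(z)|\asymp\rho\asymp|x_af_c(z)| .
\]
There are $\gg n^4$ choices of $(p,p',p'')$, and each is determined by $(p,b',c'')$. So one point $z$ serves $\gg n^2$ triples $p$. Use $\log|x_a|$, $-\log|f_b(z)|$ and $\log|f_c(z)|$ as labels, rounded as before.
\end{proof}

\begin{lem}\label{lem:units}
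Fix a number field $L$ and a finite set $\Sigma$ of its places, including the infinite ones. Consider systems with a model over $L$ whose vertices have representing vectors such that every triple satisfies $\alpha a+\beta b+\gamma c=0$ with $\Sigma$-units $\alpha,\beta,\gamma$. This class is cubic.
\end{lem}

\begin{proof}
Project generically to a plane and choose a projection $x$. Apply Lemmas~\ref{lem:sep} and~\ref{lem:label}(ii) at each $w\in\Sigma$ in turn. This reduces us to the case where, for each $w\in\Sigma$, there is a seminorm (the maximum of two linear forms) with
\[
|\alpha|_w\|a\|_w\asymp|\beta|_w\|b\|_w\asymp|\gamma|_w\|c\|_w
\]
on every triple; for these three numbers are proportional to the chordal distances. By the unit theorem, we can rescale each vertex by a $\Sigma$-unit so that its seminorm is $\asymp1$ at all places of $\Sigma$ but one. Then $\alpha/\gamma$ and $\beta/\gamma$ lie in a fixed finite set. On a subfamily they are constant, and the vectors $\alpha a/\gamma$, $\beta b/\gamma$, $c$ form an injective labelling.
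\end{proof}

\subsection*{An induction}

Let $\CM_j$ be the class of systems having a model with a projection that is constant on $j$ of the parts. Let $\CV_j$ be the class of systems having a model over a valued field of residue characteristic $0$, with a projection whose reduction $\bar x$ is injective on each triple and constant on $j$ of the parts. Theorem~\ref{thm:families} says that $\CM_0$ is cubic. We prove that
\[
\CM_3,\ \CV_3,\ \CM_2,\ \CV_2,\ \CM_1,\ \CV_1,\ \CM_0
\]
are cubic, in this order, by the next three propositions.

\begin{prop}
The classes $\CM_3$ and $\CM_2$ are cubic.
\end{prop}

\begin{proof}
For $\CM_3$, suitable multiples of $y$ on the three parts form an injective labelling.

For $\CM_2$, take $x=0$ on $B$ and $x=\infty$ on $C$. The triples are points $(y_b,y_c)$ of a Cartesian product, and $\gg n$ of the lines $u+x_as=y_a$ contain $\gg n$ of them. Elekes' theorem on rich lines in a grid \cite{El}, valid in any field of characteristic $0$ by \cite{PRRW}, states that $\gg n$ of these lines are then parallel or concurrent. In the first case we have a subfamily in $\CM_3$. In the second, $y_b-u_0=-x_a(y_c-s_0)$ gives an injective multiplicative labelling of a subfamily.
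\end{proof}

We need two known inequalities. The first is the Szemer\'edi--Trotter theorem over $\BC$ \cite{To}. It implies that, for large $h$, a set of $N$ points has
\begin{equation}\label{eq:ST}
O(N^2/h^2+N)
\end{equation}
incidences with the lines that contain at least $h$ of them. The second is a case of \cite[Theorem~1.1]{CC}. For every $\eps>0$ there is a $\tau_0>0$ such that probability distributions $\alpha,\beta,\gamma$ on a torsion-free Abelian group satisfy
\begin{equation}\label{eq:young}
\sum_{\xi+\eta+\zeta=0}(\alpha_\xi\beta_\eta\gamma_\zeta)^{2/3}\le1-\tau_0 ,
\end{equation}
unless some term has $\alpha_\xi,\beta_\eta,\gamma_\zeta>1-\eps$.

\begin{prop}
Let $1\le j\le3$. If $\CM_j$ and the classes $\CV_i$ with $i>j$ are cubic, then so is $\CV_j$.
\end{prop}

\begin{proof}
Colouring residues at random, we may restrict attention to models in which $\bar x(A)$, $\bar x(B)$, $\bar x(C)$ are disjoint and do not contain $\infty$. Put
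\[
\dens T=|T|/(|A||B||C|)^{2/3}\le1 .
\]
Suppose there are non-cubic families of this kind, and let $c_0$ be the supremum of their limiting densities. Choose one with $\dens T\ge(1-\tau)c_0$, where $\tau$ is small in terms of $c_0$.

Repeatedly delete any vertex whose degree is less than a third of the average in its part. This does not decrease $\dens T$ or $|T|^3/(|A||B||C|)$, so we retain a subfamily. All its degrees are now at least $3\eps n$, where $\eps$ depends only on $c_0$.

Translate and scale the dual plane so that the triples have integral coordinates and do not all have the same reduction. The vertices reduce to points $(\bar x,\bar y)$. For a line $\lambda$ of the residue plane, let $T_\lambda$ be the set of triples that reduce to it. Let $\alpha_\lambda,\beta_\lambda,\gamma_\lambda$ be the proportions of $A,B,C$ that reduce to points of $\lambda$.

At most one of these proportions exceeds $1-\eps$. Otherwise the bound on the degrees would put every vertex of the remaining part on $\lambda$, and then all vertices. We shall also use the following observation. If
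\begin{equation}\label{eq:gain}
\sum_\lambda(\alpha_\lambda\beta_\lambda\gamma_\lambda)^{2/3}\le1-\tau_0,\qquad \tau_0=\tau_0(c_0)>0,
\end{equation}
for a collection of lines whose sets $T_\lambda$ hold all but $\tau|T|$ triples, then $\gg n^2$ triples lie in sets $T_\lambda$ of density at least $(1+\tau)c_0$. By the choice of $c_0$, such sets form a cubic class.

If $j=3$, then multiples of $\bar y$ form a labelling whose fibres are the $T_\lambda$. Now \eqref{eq:young} gives \eqref{eq:gain}, and Lemma~\ref{lem:label}(ii) gives a contradiction.

Let $j<3$, and let $A$ not be one of the $j$ constant parts. Since $\CV_{j+1}$ is cubic, each value of $\bar x$ is taken by $o(n)$ vertices of $A$. Suppose first that boundedly many sets $T_\lambda$ hold all but $\tau|T|$ triples. For these, $\sum\alpha_\lambda\le1+o(1)$, $\sum\beta_\lambda\gamma_\lambda\le1$ and $\beta_\lambda\gamma_\lambda\le1-\eps$. H\"older's inequality gives \eqref{eq:gain}. So one $T_\lambda$ is a cubic subfamily, a contradiction.

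Otherwise $\gg n^2$ triples lie in sets $T_\lambda$ of size $o(n^2)$. Let $w_\lambda$ be the number of vertices that reduce to points of $\lambda$. Discarding thin sets as in Lemma~\ref{lem:label}, we have $|T_\lambda|\asymp w_\lambda^2$, so $w_\lambda=o(n)$. Divide the vertices into classes according to their reductions. If $w_\lambda$ is bounded on a subfamily, keep a random vertex of each class and one triple on each line. The reduction is then a model in $\CM_j$, a contradiction. So assume $w_\lambda\to\infty$.

We claim that $O(K^{-1/3}n^2)+o(n^2)$ triples have a vertex whose class is smaller than $w_\lambda/K$. Let $m\ll w/K$ run over powers of two, and let $n_m$ vertices lie in classes of size about $m$. An incidence between such a class and a line with $w_\lambda$ about $w$ accounts for $O(mw)$ triples. Put $h=(w/m)^{2/3}$.
\begin{itemize}
\item Lines containing fewer than $h$ of these classes contribute $O(hmw)$ each. The sum over $m$ is $O(K^{-1/3}|T_\lambda|)$.
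\item By \eqref{eq:ST}, the other lines contribute $O(n_m^2(m/w)^{1/3}+n_mw)$ in total.
\end{itemize}
Summing over $m$ and $w$ proves the claim.

Fix a large $K$. The remaining triples of each $T_\lambda$ lie in $O(1)$ fibres, so $\gg n^2$ of them lie in fibres of size $\gg w_\lambda^2$. These fibres belong to $\CV_3$. Lemma~\ref{lem:glue}(ii) gives a contradiction.
\end{proof}

\begin{prop}\label{prop:main}
Let $j\in\{0,1\}$. If $\CV_{j+1}$ is cubic, then so is $\CM_j$.
\end{prop}

The proof occupies the next two sections.

\section{The neighbourhood of a triple line}\label{sec:local}

A finite model can be taken over $\BC$. By Lemmas~\ref{lem:sep} and~\ref{lem:label}(ii), and the pigeonhole principle, it suffices to rule out a non-cubic family with a complex model and a projection satisfying
\[
|x_a|,\ |x_b-1|,\ |x_c+1|\le1/100 .
\]
If $j=1$, we also have a linear form $\psi_0$ which vanishes on $C$ and nowhere on $A\cup B$, and we call the vertices of $A\cup B$ \emph{free}. If $j=0$, all vertices are free and $\psi_0$ is the first coordinate. Two triples are \emph{joined} within a set of triples if they are connected in it by a chain whose consecutive members share a free vertex.

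\subsection*{Regular triples}

Give the dual plane the norm $\max(|u|,|s|)$, and write $B(p,t)$ for closed balls. Put
\[
V(p,t)=\{v:|f_v(p)|\le t\},\qquad N(p,t)=|V(p,t)| .
\]
We have $|f_v(p)-f_v(q)|\le3\|p-q\|$, so $B(p,t)$ contains at most $N(p,3t)^2$ triples. The lines of two vertices of $V(p,t)$ from different parts cross in $B(p,4t)$.

By Besicovitch's covering theorem \cite{FL}, the centres of finitely many balls can be covered by a subcollection with bounded overlap. This gives the following maximal inequality, in the plane or on a line.

\smallskip
\noindent(M)\quad\emph{For a finite set $S$ and a measure $\sigma$ of total mass $\|\sigma\|$, only $O(\|\sigma\|/\lambda)$ points of $S$ are centres of a ball $\mathcal B$ with $\sigma(\mathcal B)>\lambda|S\cap\mathcal B|$.}
\smallskip

For $S\subset T$, call $p\in S$ \emph{$K$-regular in $S$} if for every $t>0$:
\begin{enumerate}[(R1)]
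\item $N(p,2t)\le KN(p,t)$;
\item each vertex of $p$ lies on at least $N(p,t)/K$ triples of $S\cap B(p,t)$;
\item at least $N(p,t)^2/K$ triples are joined to $p$ within $S\cap B(p,t)$.
\end{enumerate}

\begin{lem}\label{lem:reg}
For every $\eps>0$ there is a $K$ such that, for every $S\subset T$, all but $\eps n^2$ triples of $S$ are $K$-regular in $S$.
\end{lem}

\begin{proof}
Call $p\in S$ \emph{dense in $S$} if, for each vertex $v$ of $p$ and each $t$, the number of triples of $S\cap B(p,4t)$ through $v$ is at least $\eta$ times the number of vertices of $V(p,t)$ outside the part of $v$. Apply (M) on the line of $v$, with $\sigma$ counting its crossings with the lines of the other parts. It shows that all but $O(\eta n^2)$ triples are dense. Let $S'$ be the set of dense triples. For $q\in S'$,
\begin{equation}\label{eq:parts}
\text{each part has at least $\eta N(q,t)/3$ vertices in $V(q,12t)$.}
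\end{equation}
To see this, use density at a vertex of $q$ lying neither in the given part nor in the part most numerous in $V(q,t)$.

We show that every $p$ which is dense in $S'$ is regular. Take a vertex $v$ of $p$ outside the part most numerous in $V(p,2t)$. It lies on $\eta N(p,2t)/3$ triples of $S'\cap B(p,8t)$. A fixed proportion of them are within $t/100$ of one of them, say $q$. So $N(q,0.03t)\gg\eta N(p,2t)$. By \eqref{eq:parts}, the set $V(q,0.36t)$ contains $\gg\eta^2N(p,2t)$ vertices $v'$ from the part of $v$. Each satisfies
\[
|f_{v'}(p)|\le|f_{v'}(q)|+8t\,|x_{v'}-x_v|\le t .
\]
This proves (R1). Property (R2), even with $S'$ in place of $S$, follows from (R1), \eqref{eq:parts} and density. For (R3), take the triples $q\in S'\cap B(p,t/100)$ through the $A$-vertex of $p$. Use density at the $B$-vertex of each, noting that $V(q,t/8)\supset V(p,t/16)$.
\end{proof}

When $S$ is not mentioned, it is $T$. Let $t_r(p)$ be the least $t$ with $N(p,t)\ge r$. If $p$ is $K$-regular and $r>K$, then $t_r(p)>0$ by (R3), and $N(p,t_r(p))\le Kr$. Call $p$ \emph{$(r,\beta)$-rich} if an irreducible cubic contains $\beta r^2$ of the triples in $B(p,t_r(p))$.

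\begin{lem}\label{lem:rich}
Let $\beta>0$. If $r>r_0(\beta)$, then for all large $n$ fewer than $\beta n^2$ triples are $(r,\beta)$-rich.
\end{lem}

\begin{proof}
Suppose not. The constants below do not depend on $r$. Keep the rich triples that are $K$-regular, for a large $K$. Vitali's covering lemma gives $\gg n^2/r^2$ disjoint balls $B(p_i,t_r(p_i))$ centred at them. In each ball, colour $\beta r^2$ triples by an irreducible cubic containing them. The set $S$ of coloured triples has size $\gg n^2$.

Let $S_0$ consist of the triples that are $K'$-regular in $S$, with $K'$ large. By (M), applied to each colour, there is a $p\in S_0$, of colour $\Gamma$ say, such that in every ball about $p$ at least half of the triples of colour $\Gamma$ belong to $S_0$. Write $N=N(p,t)$, and let $\phi(t)N^2$ be the number of triples of colour $\Gamma$ in $B(p,t)$.

For a suitable constant $C_1$, if $N\ge C_1r$ then every chosen ball meeting $B(p,5t)$ has radius less than $t/2$. Hence there are $O(N^2/r^2)$ such balls. Also $\phi(t)\gg1$ at the least $t$ with $N\ge C_1r$.

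Suppose that $N\ge C_1r$ and $\phi(t)\ge\theta$. The triples of $S_0\cap B(p,t)$ of colour $\Gamma$ have $\gg\sqrt\theta N$ vertices. By (R2), these vertices lie on $\gg\sqrt\theta N^2$ triples of $S\cap B(p,5t)$. A ball of another colour holds only $O(r)$ of these triples, since two cubics share at most nine points. Therefore
\[
\phi(5t)\ge c_1\sqrt\theta-O(1/r)\ge\theta
\]
if $\theta$ is a small constant and $r$ is large. By induction, $\Gamma$ contains $\theta n^2$ triples. This contradicts the assumption that the family is not cubic.
\end{proof}

\subsection*{A limit configuration}

Pass to an ultraproduct of the family. The coordinates now lie in $F={}^*\BC$. Sets of triples, and sets of pairs of vertices, carry the Loeb measure obtained by dividing cardinalities by $n^2$. Almost every triple $p$ is $K$-regular for some finite $K$. By Lemma~\ref{lem:rich}, the measure of the $(r,\beta)$-rich triples tends to $0$ as $r\to\infty$.

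Call a radius $t$ \emph{finite} if $N=N(p,t)$ is finite, and \emph{large} if moreover $N$ is large. Let $X=X(p)$ be the countable set of triples joined to $p$ within a ball of finite radius. Let $U_t=U(p,t)$ be the set of free vertices of $X\cap B(p,t)$. By (R3), we have $|X\cap B(p,t)|\asymp N^2$, and each free part has $\asymp N$ vertices in $U_t$. From now on constants may depend on $p$, but not on $t$.

Place each pair of vertices from different parts at the crossing of its two lines. Enclosing measurable sets in internal ones and applying (M), we obtain the following principle.

\smallskip
\noindent\textbf{Tightness.} \emph{Let $E_1,E_2,\dots$ be sets of triples, or of such pairs, whose measures tend to $0$. For almost every $p$ and every $\eps>0$, some $E_i$ has at most $\eps N(p,t)^2$ elements in $B(p,t)$ for every finite $t$.}
\smallskip

In particular, a measurable function on the triples with countably many values takes only finitely many values on all but $\eps N^2$ triples of each finite ball. Also, almost no $p$ is at finite distance from a given null set. So every ``almost every'' statement may be assumed for all $q\in X$, and $X(q)=X$ for these $q$. We use tightness only countably many times, for sets defined by countably many internal conditions.

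We record one counting fact. Consider balls $B(z,s)$ with $N(z,10s)\le m$, each centred at a different pair or triple. Then
\begin{equation}\label{eq:overlap}
\text{a given point lies in at most $m^2$ of these balls.}
\end{equation}
Indeed, if $B(z,s)$ is the largest one containing it, then all these pairs or triples have their vertices in $V(z,6s)$.

\begin{lem}\label{lem:core}
For almost every $p$ there are $\beta>0$ and arbitrarily large finite $t$ such that $p$ belongs to a subsystem of $X\cap B(p,t)$ with all degrees at least $\beta N(p,t)$.
\end{lem}

\begin{proof}
Fix $K$ and $r$. Cover the $K$-regular triples by $O_K(n^2/r^2)$ balls $B(q,t_r(q))$ centred at some of them. By (R3), the $K$-regular triples in each ball fall into $O_K(1)$ groups, each joined within the five times larger ball. In each group, repeatedly delete vertices of degree less than $\beta r$. The deleted triples have measure $O_K(\beta)$, uniformly in $r$. By Fatou's lemma, all $K$-regular triples outside a set of measure $O_K(\beta)$ survive for infinitely many $r$. Now let $\beta\to0$ and then $K\to\infty$.
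\end{proof}

\subsection*{A fundamental lemma}

A set $Z$ of free vertices \emph{splits} a triple if it contains some, but not all, of its free vertices.

\begin{lem}[Zero--one lemma]\label{lem:01}
For almost every $p$ and every $\eps>0$ there is an $\eta>0$ such that, for all $K$ and $r>K$, there is a finite $t_0$ with the following property.

Let $Z$ be a set of free vertices. Suppose that, for every finite $t$, all but $\eta N^2$ of the triples $q\in X\cap B(p,t)$ are $K$-regular and have at most $\eta r^2/K$ triples of $X\cap B(q,t_r(q))$ split by $Z$. Then one of $Z\cap U_t$ and $U_t\setminus Z$ has size at most $\eps|U_t|$ for all finite $t\ge t_0$.
\end{lem}

\begin{proof}
Let $t$ be large. Cover the triples $q\in B(p,24t)$ that satisfy the hypothesis by balls $B(q,t_r(q))$ with bounded overlap. These balls have radius at most $t$, and each contains $r^2/K$ triples, so there are $O(KN^2/r^2)$ of them. Hence $Z$ splits $O(\eta N^2)$ triples of $X\cap B(p,24t)$.

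Take a pair of free vertices from different parts, with crossing $z$. Its \emph{joining number} is the least $m$ such that the two vertices lie on triples joined within a ball $B(z,s)$ with $N(z,10s)\le m$. The pairs whose joining number is finite but exceeds $m$ have measure tending to $0$ as $m\to\infty$. Pairs from $U_t$ cross in $B(p,12t)$ and have finite joining number.

Suppose both $Z\cap U_t$ and $U_t\setminus Z$ exceed $\eps|U_t|$. Then $Z$ separates $\gg\eps^2N^2$ pairs of $U_t$ from different parts. By tightness, half of them have joining number at most some $m=m(p,\eps)$. The chain joining such a pair contains a split triple of $X$, which lies in $B(p,24t)$ once $N>m$. By \eqref{eq:overlap}, there are $\gg\eps^2N^2/m^2$ split triples. This is a contradiction if $\eta$ is small.

Finally, between two finite radii the increasing sets $U_t$ take finitely many values, and consecutive values have comparable sizes by (R1). So the same alternative holds for all $t\ge t_0$, provided $\eps$ is small, as we may assume.
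\end{proof}

Represent the vertices by vectors in $F^3$, with $\psi_0=1$ on the free ones. Each triple satisfies a relation $\alpha a+\beta b+\gamma c=0$ with non-zero coefficients. A \emph{form} is an $F$-valued function $\psi$ on the vertices of $X$ such that
\[
\alpha\psi(a)+\beta\psi(b)+\gamma\psi(c)=0
\]
for every triple of $X$. Linear forms on $F^3$ are examples. Any finite-dimensional space of forms that contains these defines a model of $X$.

\begin{lem}\label{lem:norm}
For almost every $p$ and every $\eps>0$ there are a finite radius $t_0$ and an integer $\pi_0$ with the following property. Take any valuation of $F$ whose residue characteristic is $0$ or exceeds $\pi_0$, and any non-zero form $\psi$. Then there is a value $\|\psi\|\ne0$ such that, for every finite $t\ge t_0$,
\[
|\psi(v)|=\|\psi\|\quad\text{for all but $\eps|U_t|$ vertices $v\in U_t$.}
\]
\end{lem}

\begin{proof}
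Let $Z$ be a set of free vertices on which all values of $|\psi|$ are smaller than all its values on the other free vertices. Suppose that $q$ is $K$-regular and that $Z$ splits $\beta r^2$ triples of $X\cap B(q,t_r(q))$.

Extend the valued field by an infinitesimal, and add to $\psi$ a generic, sufficiently small linear form. Then $\psi/\psi_0$ is injective on each of these finitely many triples. Together with a generic third form, it is a projection of a planar model of them. Keep the triples that are split in the most frequent way, and invert the projection if $j=0$ and only one vertex is in $Z$. We are then in case (a) of Lemma~\ref{lem:sep} if $j=0$, and in case (b) if $j=1$.

In residue characteristic $0$, the systems with such a model form a cubic class, by Lemmas~\ref{lem:sep} and~\ref{lem:label}(ii) and the assumption on $\CV_{j+1}$. So $q$ is $(r,\beta')$-rich for large $r$, with $\beta'=\beta'(\beta,K)>0$. The same holds in residue characteristic greater than some $\pi_0(r,K)$. Indeed, only finitely many systems are involved, and an ultraproduct of such models with growing residue characteristic has residue characteristic $0$.

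Given $\eta$, choose $K$, put $\beta=\eta/K$, and then choose $r$. By tightness and Lemma~\ref{lem:rich}, we can do so in such a way that the hypothesis of Lemma~\ref{lem:01} holds for all these sets $Z$ at once. Applying that lemma to the sets $\{|\psi|\le\rho\}$ and $\{|\psi|<\rho\}$, with $\eps/2$, gives a value $\|\psi\|$ as stated, except that it might be zero.

If it were zero, then $\psi$ would vanish on all but $o(N)$ vertices of $U_t$ as $t$ grows. Take a vertex with $\psi\ne0$, and the subsystems of Lemma~\ref{lem:core} containing it. A triple never has exactly one vertex with $\psi\ne0$. So $\psi$ is non-zero on $\gg N$ vertices of the subsystem. If one of them is not free, its triples supply $\gg N$ free ones. This is a contradiction.
\end{proof}

\section{Heights}\label{sec:heights}

Fix a typical $p$. By Lemma~\ref{lem:norm}, a form is determined by its values on a finite set. So the forms make up the dual of a space $E$ of finite dimension $d\ge3$, and $X$ has a model in $\BP(E)$ which projects to the planar one. For each valuation allowed in Lemma~\ref{lem:norm}, $\|\cdot\|$ is an ultrametric norm on $E^*$. We use the same notation for the dual norm on $E$ and its exterior powers.

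For $q\in X$, put $W(q)=U(q,t_0)$, where $t_0$ is given by Lemma~\ref{lem:norm} for $q$ and $\eps=1/10$. No hyperplane contains more than a tenth of $W(q)$. The norm obtained from $q$ is the same as the one obtained from $p$. This follows from $U(p,t)\subset U(q,2t)\subset U(p,3t)$ for large $t$, on using at $p$ an $\eps$ that depends only on $p$.

\begin{lem}\label{lem:compare}
Choose coordinates on $E$ and vectors representing $W(q)$, over a subfield on which the valuation is real-valued. Suppose that all their non-zero coordinates and $d\times d$ minors $\xi$ satisfy $\big|\log|\xi|\big|\le e$. Then, over this subfield, $\|\cdot\|$ is proportional to the maximum norm in these coordinates, up to a factor $\exp O(de)$.
\end{lem}

\begin{proof}
Let $\psi$ have maximum norm $1$. Then $|\psi(a)|\le\exp e$ on $W(q)$. By Cramer's rule, the vectors with $|\psi(a)|<\exp(-de)$ contain no basis, so they make up at most a tenth of $W(q)$. Given a second such form $\psi'$, some $a\in W(q)$ avoids both of these sets and both exceptional sets of Lemma~\ref{lem:norm}. Then $\|\psi\|/\|\psi'\|=|\psi(a)/\psi'(a)|=\exp O(de)$.
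\end{proof}

Form the graph joining each triple of $X$ to its three vertices, and write the coefficients of the relations on its edges. The alternating product of the coefficients around a cycle is unchanged when vectors or relations are rescaled. We can rescale so that the coefficients on a spanning tree are $1$. All the others are then cycle products.

\subsection*{The coefficients are algebraic}

We shall need the following simple fact about curves.

\begin{lem}\label{lem:sheets}
For all $D$ and $\delta>0$ there is an $R$ for which the following is impossible. There are balls $B(q_i,s_i)$, $0\le i\le D$, with $\|q_i-q_{i'}\|\ge R\max(s_i,s_{i'})$ for $i\ne i'$. There is a complex plane curve of degree $D$ which, for each $i$, has $D+1$ points $v$ with $|x_v|\le2$ and $|f_v(q_i)|\le3s_i$, whose coordinates $x_v$ differ pairwise by at least $\delta$.
\end{lem}

\begin{proof}
Take counterexamples $G(x,y)=0$ with $R\to\infty$, and write $q_i=(u_i,u_i')$. After normalisation, $G(x,u_i+u_i'x+s_iy)$ converges along a subsequence to a non-zero polynomial. The limit vanishes at $D+1$ points with distinct $x$, so it involves $y$. Hence, for a generic fixed $x_0$, the polynomial $G(x_0,\cdot)$ is non-zero and has a root within $O(s_i)$ of $u_i+u_i'x_0$ for each $i$. These $D+1$ roots are distinct for large $R$, which is impossible.
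\end{proof}

\begin{prop}\label{prop:alg}
All cycle products of $X$ are algebraic numbers.
\end{prop}

\begin{proof}
Suppose not. For $q\in X$, choose a finite connected subsystem $Y(q)\subset X$ which contains $q$, the vertices of $W(q)$, and a cycle with transcendental product. Take it so large that every solution of its relations agrees on $W(q)$ with a form. This is possible because decreasing chains of finite-dimensional spaces stabilise.

By tightness there is an $m$ such that, for all large $t$, there are $\gg N^2$ \emph{good} triples $q\in X\cap B(p,t)$, for which $Y(q)$ lies in a ball $B(q,s)$ with $N(q,10s)\le m$. Then $Y(q)\subset B(p,2t)$.

Let $F_0$ be a finitely generated extension of $\Qbar$ containing the coordinates of the finitely many vertices used below. The prime divisors $w$ of a normal projective model of $F_0$, weighted by degree, satisfy the product formula. The height $\sum_w\big|\log|\xi|_w\big|$ vanishes only for $\xi\in\Qbar$. Extend each $w$ to $F$; its residue characteristic is $0$. By Lemma~\ref{lem:compare}, the norms $\|\cdot\|_w$ are given by lattices over $F_0$, and these are standard for almost all $w$.

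\smallskip
\emph{Step 1: heights are bounded by congruences.} Put
\[
\dist_w(a,b)=\frac{\|a\wedge b\|_w}{\|a\|_w\|b\|_w},\qquad
g(a,b)=-\sum_w\log\dist_w(a,b) .
\]
Let $g_q$ be the sum of $g$ over all pairs contained in triples of $Y(q)$. For every relation,
\begin{equation}\label{eq:ratio}
|\alpha|_w\|a\|_w:|\beta|_w\|b\|_w:|\gamma|_w\|c\|_w
=\dist_w(b,c):\dist_w(c,a):\dist_w(a,b).
\end{equation}
So, for good $q$, the cycle products of $Y(q)$ have height $O(g_q)$. In particular $g_q>0$.

Normalise the coefficients of $Y(q)$ on a spanning tree and solve its relations by Cramer's rule. This gives coordinates $\psi^q_1,\dots,\psi^q_d$ on $E$, and vectors representing $W(q)$, to which Lemma~\ref{lem:compare} applies with $\sum_we_w=O(g_q)$. Thus for some numbers $o_w(q)$ and all non-zero vectors $a$,
\[
\log\|a\|_w=\log\max_i|\psi_i^q(a)|_w+o_w(q)+O(e_w) .
\]
Apply this to the determinant of a basis. The product formula shows that $\sum_wo_w(q)$ is within $O(g_q)$ of a number independent of $q$.

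Choose a good $q_0$ with $g_{q_0}$ least, write $\psi_i=\psi_i^{q_0}$, and put
\[
H(a)=\sum_w\log\Big(\|a\|_w\max_{1\le i\le d}\|\psi_i\|_w\Big)\ge0 .
\]
Then $H=O(g_q)$ on $W(q)$ for every good $q$. By \eqref{eq:ratio} and the product formula, $H$ varies by $O(g_q)$ on a triple of $Y(q)$. So $H=O(g_q)$ on all of $Y(q)$. Hence some pair of vertices in a triple of $Y(q)$, which we denote by $a,b$, satisfies
\begin{equation}\label{eq:edge}
g(a,b)>0,\qquad g(a,b)\gg H(a)+H(b).
\end{equation}

\emph{Step 2: both vertices of this pair are free.} Only $j=1$ needs proof. Fix $w$ and extend $\psi_0$ to a basis $\psi_0,\chi_1,\dots,\chi_{d-1}$ of the lattice of forms of norm at most $1$. We claim that every free vertex $a_0$ of $Y(q)$ has integral coordinates $\chi_i(a_0)$.

If not, change the basis so that $|\chi_1(a_0)|>1$ and $\chi_2(a_0)=0$. Take a large subsystem containing $a_0$ as in Lemma~\ref{lem:core}, with $N'$ vertices. All but $o(N')$ of its free vertices are integral, uniformly in $w$. For an integral partner $b$ of $a_0$, the third vertex $c$ is proportional to $b-a_0$, so $|\chi_2(c)|<|\chi_1(c)|$. These vertices $c$ lie on $\gg N'^2$ triples whose free vertices $a',b'$ are both integral. Each such triple has $|\chi_2(a')-\chi_2(b')|<1$. So $\gg N'$ vertices share one residue $\bar\mu$ of $\chi_2$. Since $\|\chi_2-\mu\psi_0\|=1$, this contradicts Lemma~\ref{lem:norm}.

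The claim shows that free vertices reduce to points off the hyperplane $\psi_0=0$, which contains $C$. So $g=0$ on the pairs that involve $C$.

\smallskip
\emph{Step 3: a curve of bounded degree.} By \eqref{eq:overlap}, the pairs \eqref{eq:edge} form a graph on $U_{2t}$ with $\gg N^2$ edges. Pass to a subgraph with all degrees $\gg N$. Let $D$ be a large constant and $M=\binom{D+2}2$. Choose vertices $a_1,\dots,a_M$ of the subgraph independently at random. With probability at least $1/2$, each is adjacent to $\gg M$ of the others, with a constant independent of $D$.

The sum $g(a_i,a_{i'})$ counts, with weights, the pairs $(w,\nu)$ such that $a_i$ and $a_{i'}$ are congruent modulo the $\nu$th power of the maximal ideal of $w$. Let $g'(a_i,a_{i'})$ count only those for which no third chosen vertex is congruent to them. A residue class lies in a hyperplane of the reduction. By Lemma~\ref{lem:norm}, it therefore contains $o(N)$ vertices of $U_{2t}$, uniformly in $w$. By Markov's inequality, with probability $1-o(1)$ the chosen vertices are distinct and $g'\ge g/2$ on all their pairs. So, by \eqref{eq:edge}, with probability at least $1/3$ we have
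\begin{equation}\label{eq:det}
\sum_{i<i'}g'(a_i,a_{i'})>D\sum_iH(a_i),
\end{equation}
provided $D$ is large enough.

Evaluate any $M$ monomials of degree $D$ in $\psi_1,\dots,\psi_d$ at the $a_i$, and take the determinant. At a place $w$, scale the vectors to have norm $1$ and the forms, by a common factor, to have norm at most $1$. The pairs contributing to $g'$ at $w$ are disjoint. We subtract their rows from each other, and each pair makes the determinant divisible by the corresponding power of the maximal ideal. If the determinant were non-zero, the product formula would contradict \eqref{eq:det}.

So the $D$th symmetric powers of the $a_i$ are linearly dependent, and the same holds in the planar model. Thus, with probability at least $1/3$, some $a_i$ lies on every plane curve of degree $D$ through its predecessors. Such curves exist, since there are fewer than $M$ predecessors. Hence a curve of degree $D$ contains $\gg N$ vertices of the subgraph. Their edges give a set $S\subset X\cap B(p,2t)$ of $\gg N^2$ triples, each having a free vertex on the curve.

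\smallskip
\emph{Step 4: the contradiction.} By (M) and tightness, there are $\gg N^2$ triples $q\in S$ which are $K$-regular and satisfy $|S\cap B(q,s)|\gg N(q,s)^2$ for all $s\le t$. For these $q$, at least a fixed proportion $\kappa$ of $U(q,s)$ lies on the curve.

Apply Lemma~\ref{lem:norm} at $q$, for the valuation of $F$ whose ring consists of the bounded elements, with $\eps$ small in terms of $\kappa$, $D$ and $K$. Let $s$ be the resulting radius. For any bounded $x_0$, the value $|x-x_0|$ is constant on all but a proportion $2\eps$ of $U(q,s)$. It equals $1$ on a whole free part, so that constant is $1$. Hence the vertices of $U(q,s)$ on the curve have at least $D+1$ different standard parts of $x$.

By tightness, for $\gg N^2$ of these $q$, the number $N(q,s)$ is bounded and any two different standard parts of $x$ on $U(q,s)$ differ by more than a fixed $\delta>0$. For each $R$, the ball $B(q,Rs)$ then contains $O(1)$ triples. For large $t$ we can therefore select $D+1$ of these $q$ so far apart that they contradict Lemma~\ref{lem:sheets}.
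\end{proof}

\subsection*{Proof of Proposition \ref{prop:main}}

By Proposition~\ref{prop:alg}, the model of $X$ in $\BP(E)$ is defined over $\Qbar$. If $j=1$, so is the hyperplane containing $C$: since $X$ is joined, every form vanishing on $C$ is a multiple of $\psi_0$. Finite configurations over $\Qbar$ have countably many projective types, so tightness applies to these types.

We first find a number field. Take a small $\eps$, and let $\eta$ be given by Lemma~\ref{lem:01}. By tightness and Lemma~\ref{lem:norm}, we can choose $K$, then $\eta'$ small in terms of $\eta,K,d$, then $r$, and then a number field $L$, so that all but $\eta N^2$ triples $q$ of $X$ in each finite ball have the following properties:
\begin{itemize}
\item $q$ is $K$-regular;
\item the free vertices of $X\cap B(q,t_r(q))$ are projectively equivalent to an $L$-rational configuration;
\item no hyperplane contains more than $\eta'r$ of these vertices.
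\end{itemize}
Let $t_0$ be given by Lemma~\ref{lem:01}. Fix algebraic coordinates on $E$, and enlarge $L$ so that $U_{t_0}$ is $L$-rational, as well as the hyperplane containing $C$ if $j=1$.

Let $Z$ be the set of $L$-rational free vertices, and let $q$ be as above. If $Z$ contains $d+1$ of the free vertices of $X\cap B(q,t_r(q))$ in general position, then it contains all of them. Otherwise those that it contains lie in at most $d$ hyperplanes. In both cases $Z$ splits at most $\eta r^2/K$ triples there. By Lemma~\ref{lem:01}, it contains all but $\eps|U_t|$ vertices of $U_t$ for every finite $t\ge t_0$. So $\gg N^2$ triples of $X\cap B(p,t)$ are $L$-rational.

Next we find a set of places. By tightness, for $\gg N^2$ of these triples $q$, the configuration $W(q)\cup q$ has one of finitely many projective types, and the integer $\pi_0$ of Lemma~\ref{lem:norm} is bounded. Choose algebraic coordinates for each type. Outside a fixed finite set of primes, Lemma~\ref{lem:compare} applies with $e=0$, and the three vertices of $q$ have distinct reductions. The same lemma applies with $e=0$ to $W(p)$ in our fixed coordinates. So the vertices of $q$ have distinct reductions in the fixed coordinates as well, at all places of $L$ outside a finite set $\Sigma$.

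Enlarge $\Sigma$ so that the ring of $\Sigma$-integers is principal, and represent the vertices by primitive vectors. By \eqref{eq:ratio}, the relations of these $\gg N^2$ triples have $\Sigma$-unit coefficients. Neither $L$ nor $\Sigma$ depends on $t$. By Lemma~\ref{lem:units}, there is a $\beta=\beta(p)>0$ such that $p$ is $(r,\beta)$-rich for all large $r$.

This holds for almost every $p$, contradicting Lemma~\ref{lem:rich}. Proposition~\ref{prop:main} and Theorem~\ref{thm:families} follow. \qed

\section{Theorems on lines}\label{sec:lines}

\subsection*{Many triple lines}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $k\ge10$. Choose one triple on each triple line, and divide $\CH$ into three parts at random. This gives a system with at least $2cn^2/9$ triples. If (i) fails, Theorem~\ref{thm:families} gives an irreducible cubic containing $\gg n^2$ of them. These triples have $\gg n$ vertices.
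\end{proof}

\subsection*{Four-in-a-line}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Take $k>3\ell+10$, so that no $k$-grid lies on a reducible cubic. As long as more than $\eps n^2$ collinear triples are uncovered, they lie on $\gg n^2$ lines. The preceding argument then covers $\gg n^2$ of them by one more irreducible cubic. There are $O(\ell n^2)$ collinear triples, so the process ends after boundedly many steps.

Only $O(1)$ points lie on two of these cubics, and they lie on $O(n)$ connecting lines. Suppose another line has four points of $\CH$ and all its triples are covered. The four points would then lie on one irreducible cubic, which is impossible. So at most $\eps n^2+O(n)$ lines have four or more points.
\end{proof}

\subsection*{Ordinary lines}

\begin{proof}[Proof of Theorem~\ref{thm:SG}]
We may assume that there are at most $n$ ordinary lines. Apply Theorem~\ref{thm:cover} with a small $\eps$. All but $O(\eps n^2)$ pairs then belong to a collinear triple on one of the cubics. Since the cubics pairwise share at most nine points, one of them, $\Gamma$, contains all but $O(\eps n)$ points of $\CH$.

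Let $Q$ be the set of points of $\CH$ that are regular points of $\Gamma$, and use the group law with origin at a flex. We have $-a-b\in Q$ for all but $O(\eps n^2)$ pairs $a,b\in Q$. By \cite[Proposition~A.5]{GT}, a set with this property differs in $O(\eps n)$ points from a coset $z+G$ of a finite subgroup, with $3z\in G$.

The map $a\mapsto-2a$ preserves this coset and is at most four-to-one. Also, at most nine points satisfy $3a=0$. So for all but $O(\eps n)$ points $a\in Q$, the tangent at $a$ meets $\Gamma$ in exactly two points, $a$ and $-2a$, and both belong to $\CH$. These tangents are distinct. Each of the $O(\eps n)$ points of $\CH$ outside $\Gamma$ lies on at most six of them. The remaining $(1-O(\eps))n$ tangents are ordinary lines.
\end{proof}

\section{Concluding remarks}

Alternative (i) of Theorem~\ref{thm:main} gives only a grid of bounded size, so sets with long lines are not fully described. We have not resolved the following questions. The first is from \cite{ES}, and Example~\ref{ex:lattice} shows that its exponent cannot exceed $1/2$.

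\begin{prob}
Does every large set of $n$ points with $cn^2$ triple lines have $n^{\alpha(c)}$ points on a possibly reducible cubic, for some $\alpha(c)>0$?
\end{prob}

\begin{prob}
Is every sufficiently large complex Sylvester--Gallai configuration a Fermat configuration? By Theorem~\ref{thm:SG}, any infinite sequence of other examples must have lines of unbounded size.
\end{prob}

\begin{prob}
Find an explicit bound for the order of a Steiner triple system that can be realised in $\BP^2(\BC)$.
\end{prob}

\end{document}
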